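\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\U}{\ensuremath{\mathcal U}}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\mcs}{mcs}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\title{The MaxCut Problem on (Mixed) Unit Interval Graphs:\\
A Quasi-Polynomial Algorithm and a Barrier to Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Unit interval graphs are the intersection graphs of closed intervals of length one. In mixed unit interval graphs, open and semi-closed intervals of length one are allowed too. Whether MaxCut is polynomial-time solvable or NP-hard on these classes is a long-standing question. Kratochvíl, Masařík, and Novotná solved the problem in time $2^{\tilde O(\sqrt n)}$.

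We solve it in time $2^{O(\log^4 n)}$ on mixed unit interval graphs and in time $2^{O(\log^3 n)}$ on unit interval graphs. Hence it is not NP-hard unless all of NP can be solved in quasi-polynomial time. We also prove that it has no polynomial-time algorithm, even on unit interval graphs, unless $\mathsf{FPT}=\mathsf{W}[2]$. Barring these two collapses, the problem is NP-intermediate.
\end{abstract}

\section{Introduction}

An \emph{interval graph} has a vertex for each member of a finite family of real intervals, and an edge for each intersecting pair. If all the intervals are closed and of length one, we obtain a \emph{unit interval graph}. If each unit interval may contain or omit either of its endpoints, we obtain the larger class of \emph{mixed unit interval graphs}. Both classes can be described by arranging the vertices in rows and columns. These descriptions are the \emph{bubble model} of Heggernes, Meister, and Papadopoulos~\cite{HMP} and the \emph{\U-bubble model} of Kratochvíl, Masařík, and Novotná~\cite{KMN}.

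The MaxCut problem asks for a bipartition of the vertices with as many edges as possible between the parts. Adhikary, Bose, Mukherjee, and Roy~\cite{ABMR} proved it NP-complete on interval graphs. Hardness was extended to representations with four interval lengths by de Figueiredo, de Melo, Oliveira, and Silva~\cite{FMOS}, and with two lengths by Barsukov and Roy~\cite{BR}. Approximation schemes for interval graphs were found very recently~\cite{AA,DL}.

For a single length, polynomial-time algorithms were published in 1999~\cite{BKN} and in 2017~\cite{BES17}. Both are incorrect~\cite{BFGKN,KMN}, and the question was still listed as open in November 2026~\cite{AA}. Boyac{\i}, Ekim, and Shalom~\cite{BES20} showed that the problem is fixed-parameter tractable in the largest number of non-empty bubbles in a column. To our knowledge, the best running time in terms of the number $n$ of vertices has remained the bound $2^{\tilde O(\sqrt n)}$ of~\cite[Theorem~2]{KMN}. We replace it by a quasi-polynomial one.

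\begin{thm}\label{t_alg}
A maximum cut can be found deterministically in time $2^{O(\log^4 n)}$ in a mixed unit interval graph, and in time $2^{O(\log^3 n)}$ in a unit interval graph.
\end{thm}

The second part of the paper shows that polynomial time should not be expected. An instance of \textsc{Cover} consists of $K$ lists, each containing $N$ subsets of $\{0,\dots,N-1\}$. The question is whether one can pick a set from each list so that the chosen sets cover $\{0,\dots,N-1\}$.

\begin{thm}\label{t_hard}
Given an instance of \textsc{Cover}, one can construct in time $(K^KN)^{O(1)}$ a unit interval graph and an integer such that the graph has a cut of at least that size if and only if the instance has a solution.
\end{thm}

\begin{cor}\label{c_main}
The following statements hold.
\begin{enumerate}[(i)]
\item If MaxCut is NP-hard on mixed unit interval graphs, then every problem in NP can be solved in time $2^{O(\log^4 n)}$.
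\item If MaxCut is polynomial-time solvable on unit interval graphs, then $\mathsf{FPT}=\mathsf W[2]$, and satisfiability of CNF formulas of length $s$ with $v$ variables can be decided in time $2^{O(\sqrt{v\log v})}s^{O(1)}$.
\item If MaxCut is solvable on unit interval graphs in time $2^{O(\log^c n)}$, where $1\le c<2$, then 3-SAT with $v$ variables can be decided in time $2^{O((v\log v)^{c/2})}$.
\end{enumerate}
\end{cor}

Both theorems are unconditional. In particular, we do not use the Exponential Time Hypothesis, a refutation of which has been announced according to~\cite{AA}.

The algorithm computes a short list of candidate cuts for each column, and combines the lists by dynamic programming as in~\cite{KMN,BES20}. The lists are short because of an exchange argument: two neighboring columns cannot contain many interleaved groups of vertices that are cheap to move. This is similar in spirit to the Coulomb gap argument of Efros and Shklovskii~\cite{ES}. The reduction uses a grid encoding in the style of Marx~\cite{Marx}, large blocks of twins with forced sides as in~\cite{ABMR,BR}, and the classical inverse eigenvalue problem for Jacobi matrices~\cite{dBG}.

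\subsection{Preliminaries and Notation}

Graphs are finite and simple, and $n\ge2$. We write $u\sim v$ for adjacency, $N[v]$ for the closed neighborhood, and $\mcs(G)$ for the size of a maximum cut. The matrix $M$ is the adjacency matrix \emph{plus the identity matrix}. Logarithms are binary, $\one$ is the all-ones vector, and $\|\cdot\|$ is the Euclidean or the operator norm.

A \U-bubble model assigns to each vertex a column, a row, and a type in $\{+,-\}^2$. The columns $C_j$ are cliques, and all other edges join consecutive columns. Vertices $u\in C_j$ and $v\in C_{j+1}$ are adjacent if and only if either $v$ has a smaller row index than $u$, or they share a row, $u$ has type $(*,+)$, and $v$ has type $(+,*)$. Every mixed unit interval graph has such a model, and it can be computed in polynomial time~\cite{KMN,TK}. Columns outside the range of the model are empty.

An \emph{ordered model} also consists of columns that are cliques, with other edges only between consecutive columns. In addition, it has a linear order $\prec$ on all vertices such that
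\begin{equation}\label{e_order}
u\sim v\iff v\prec u\qquad\text{for }u\in C_j,\ v\in C_{j+1}.
\end{equation}
Reading a bubble model~\cite{HMP} row by row, each row from left to right, gives an ordered model of any unit interval graph in polynomial time. Conversely, any choice of columns and of a linear order defines a unit interval graph: let the interval of $v\in C_j$ start at $j+\theta_v$, where $\theta_v\in(0,1)$ increases along $\prec$.

\section{Quasi-polynomial algorithm}\label{s_alg}

In this section we prove Theorem~\ref{t_alg}. We show that rough guesses of an optimal cut on $C_{j-1}$ and $C_{j+1}$, together with $O(\log^2n)$ additional bits, yield a guess on $C_j$ that is twice as accurate. After $O(\log n)$ such steps the guess is exact.

\subsection{Notation}

Fix a bijection $\iota\colon V(G)\to\{1,\dots,n\}$. For $x\in\{0,1\}^{V(G)}$, put
\[
H(x)=\tfrac12x^TMx+c^Tx,\qquad\text{where } c_v=-\tfrac12|N[v]|+\frac{\iota(v)}{4n^2}.
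\]
Then $H(x)$ is $-\frac12$ times the size of the cut $x$, plus a number in $[0,\frac14]$. So every minimizer of $H$ is a maximum cut. \emph{For the rest of this section, $x$ is a fixed minimizer}, and $x_v$ is called the \emph{value} of $v$.

Let $h=Mx+c$. The numbers $h_v$ are distinct multiples of $1/(4n^2)$, and $|h_v|\le n/2+1/4$. We have
\[
H(x+d)-H(x)=h^Td+\tfrac12d^TMd,
\]
and the last term vanishes if $d$ has sum zero and is supported in one column. Hence, if $u$ and $v$ share a column and $x_u=1$, $x_v=0$, then $h_u<h_v$. It follows that for each $j$ there is an odd multiple $\mu_j\in[-n,n]$ of $1/(8n^2)$ such that a vertex $v\in C_j$ has value $1$ if and only if $h_v<\mu_j$. The \emph{margin} of $v$ is $w_v=|h_v-\mu_j|$. It lies between $1/(8n^2)$ and $2n$.

A subset of a column is \emph{balanced} if it contains equally many vertices of each value. Let $P\subseteq C_j$ and $R\subseteq C_{j\pm1}$ be balanced, and write $d_v=1-2x_v$. Flipping all values in $P\cup R$ cannot decrease $H$, so
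\begin{equation}\label{e_flip}
\sum_{v\in P\cup R}w_v+\sum_{v\in P,\ u\in R,\ u\sim v}d_ud_v\ \ge\ 0 .
\end{equation}

\begin{definition}
Let $E>0$. A subset of a column is \emph{$E$-cheap} if it is balanced and, for every $\theta>0$, at most $E/\theta$ of its vertices have margin greater than $\theta$. A $0/1$ vector $y$ is \emph{$E$-accurate} on $C_j$ if the set $\{v\in C_j: y_v\ne x_v\}$ is contained in an $E$-cheap set.
\end{definition}

A vector with the correct number of ones on $C_j$ is $2n^2$-accurate there. If $E<1/(8n^2)$, then only the empty set is $E$-cheap, so an $E$-accurate vector agrees with $x$ on $C_j$.

A \emph{strand} is a set $B\subseteq C_j$ together with a linear order $\prec$ on $C_{j-1}\cup B\cup C_{j+1}$ such that \eqref{e_order} describes all adjacencies between $B$ and the two neighboring columns. In an ordered model, every column is a strand. In a \U-bubble model, the vertices of $C_j$ of any one type form a strand. To see this, sort by rows. The vertices of $B$ in one row are twins. Within that row, put their non-neighbors in $C_{j-1}$ and their neighbors in $C_{j+1}$ before them, and all other vertices after them.

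For a strand $B\subseteq C_j$, a vertex $v\in B$, and $y\in\{0,1\}^{C_{j-1}\cup C_{j+1}}$, define
\[
g_v(y)=c_v+\sum_{u\in C_{j+1},\,u\prec v}y_u-\sum_{u\in C_{j-1},\,u\prec v}y_u .
\]
Let $\nu=\mu_j-\sum_{u\in C_{j-1}\cup C_j}x_u$. By \eqref{e_order}, $g_v(x)-\nu=h_v-\mu_j$. Therefore
\begin{equation}\label{e_threshold}
x_v=1\iff g_v(x)<\nu,\qquad\text{and}\qquad w_v=|g_v(x)-\nu|.
\end{equation}

\subsection{An exchange argument}

Fix a strand $B\subseteq C_j$ and a number $E>0$, and let $\varepsilon=2^{-11}$. A \emph{segment} is a set of consecutive elements in the order of the strand. For $m\in\{1,2,4,\dots\}$, we call a segment $I$
\begin{itemize}
\item \emph{$m$-movable} if there are $s\in\{j-1,j+1\}$ and $\sigma\in\{0,1\}$ such that, among the vertices of $C_s$ with margin at most $E/m$, at least $m$ have value $\sigma$ and lie in $I$, and at least $m$ have value $1-\sigma$ (these may lie anywhere);
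\item \emph{$m$-sensitive} if, among the vertices of $I\cap B$ with margin at most $\varepsilon m$, each value occurs more than $4E/m$ times.
\end{itemize}
An $m$-sensitive segment is also $m'$-sensitive for all $m'\ge m$.

\begin{lemma}\label{l_exchange}
For each $m$, a family of disjoint segments that are both $m$-movable and $m$-sensitive has at most $14$ members.
\end{lemma}
\begin{proof}
Suppose there are $15$, and divide them into five consecutive triples. The \emph{span} of a triple is the shortest segment containing it. In two of the triples, the middle segments are $m$-movable with the same pair $(s,\sigma)$. Take $m$ vertices of $C_s$ with value $1-\sigma$ and margin at most $E/m$. The two spans are disjoint. So for one of the two triples, say $I_1,I_2,I_3$, at least $m'=\lceil m/2\rceil$ of these vertices lie outside its span. Let $R$ consist of $m'$ such vertices and of $m'$ vertices of $I_2\cap C_s$ with value $\sigma$ and margin at most $E/m$.

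By \eqref{e_order}, the function $v\mapsto\sum_{u\in R,\,u\sim v}d_u$ is constant on $I_1\cap B$ and on $I_3\cap B$, and the two constants differ by $m'$. Let $q=\lfloor4E/m\rfloor+1$. Form $P\subseteq B$ from $q$ vertices of value $0$ in the segment with the smaller constant and $q$ vertices of value $1$ in the other one, all with margin at most $\varepsilon m$. The left side of \eqref{e_flip} is then at most
\[
2m'E/m+2q\varepsilon m-qm'.
\]
This is negative, because $2E/m<q/2$ and $2\varepsilon m\le m'/2$. We have a contradiction.
\end{proof}

\subsection{Improving a guess}

Let $\Theta$ be the set of multiples of $1/(2^{13}n^2)$ in $[-4n,4n]$. The next lemma says that \eqref{e_threshold} remains nearly true for a guess $y$ in place of $x$, if we may change the threshold $O(\log n)$ times.

\begin{lemma}\label{l_improve}
There is an absolute constant $c_0$ with the following property. For every strand $B\subseteq C_j$ and every $E>0$, there are an $(E/8)$-cheap set $D\subseteq B$ and functions $\tau_y\colon B\to\Theta$, one for each $y\in\{0,1\}^{C_{j-1}\cup C_{j+1}}$, such that:
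\begin{enumerate}[(a)]
\item $\tau_y(v)$ depends on $y$ only through the entries $y_u$ with $u\prec v$;
\item for every $y$ and every $v\in B\setminus D$, we have $x_v=1$ if and only if $g_v(y)<\tau_y(v)$;
\item if $y$ is $E$-accurate on $C_{j-1}$ and on $C_{j+1}$, then $\tau_y$ changes at most $c_0\log n$ times along $\prec$.
\end{enumerate}
\end{lemma}
\begin{proof}
We cut the order into \emph{pieces}, independently of $y$. Repeatedly remove the shortest initial segment that is both $m$-movable and $m$-sensitive for some $m$. When there is none, the remainder is the last piece. For a piece $J$, let $m(J)$ be the largest $m$ for which $J$ is $m$-movable, or $1$ if there is no such $m$. Every piece $J$, except possibly the last, is $m(J)$-movable and $m(J)$-sensitive. By Lemma~\ref{l_exchange}, each number occurs as $m(J)$ at most $15$ times. Since $m(J)\le n$, there are $O(\log n)$ pieces.

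\smallskip\noindent\emph{The set $D$.}
Let $J$ be a piece with $m=m(J)\ge2$, and let $J^-$ be $J$ without its last element. Then $J^-$ is $(m/2)$-movable. By the choice of $J$, it is not $(m/2)$-sensitive. Consider the vertices of $J^-\cap B$ with margin at most $\varepsilon m/2$, and let $\sigma_J$ be a least frequent value among them. It occurs at most $8E/m$ times. Put into $D$ all of these vertices that have value $\sigma_J$, and equally many of those with the other value.

The resulting set $D$ is balanced. The number of its vertices with margin greater than $\theta$ is at most
\[
\sum_{m>2\theta/\varepsilon}15\cdot\frac{16E}{m}\le\frac{240\,\varepsilon E}{\theta}\le\frac{E}{8\theta},
\]
where $m$ runs over powers of two. So $D$ is $(E/8)$-cheap.

\smallskip\noindent\emph{The thresholds.}
Let $p_v=g_v(y)-g_v(x)$, an integer with $|p_v|\le n$. In a piece $J$ with $m=m(J)\ge2$, put $\alpha=\varepsilon m/4$ and scan $J^-\cap B$ while keeping a number $\hat p$. We reset $\hat p$ to $p_v$ at the first vertex, and whenever the current vertex $v$ has $|p_v-\hat p|>\alpha$. After the possible reset we define
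\[
\tau_y(v)=\begin{cases}\nu+\hat p+\alpha&\text{if }\sigma_J=0,\\ \nu+\hat p-\alpha&\text{if }\sigma_J=1.\end{cases}
\]
For all remaining $v\in B$, put $\tau_y(v)=\nu+p_v$. All these numbers belong to $\Theta$, and (a) holds.

For the remaining vertices, the test in (b) is exactly \eqref{e_threshold}. For a scanned vertex, it reads $g_v(x)-\nu<\zeta$, where $\zeta\in[0,2\alpha]$ if $\sigma_J=0$ and $\zeta\in[-2\alpha,0]$ if $\sigma_J=1$. It can be wrong only if $x_v=\sigma_J$ and $w_v\le2\alpha=\varepsilon m/2$. In that case $v\in D$. This proves (b).

For (c), let $J$ be any piece and $m=m(J)$. Suppose that an $E$-cheap subset of $C_{j-1}$ or $C_{j+1}$ has at least $8m$ vertices in $J$. Then it has $4m$ vertices of one value in $J$ and, being balanced, $4m$ vertices of the other value. At most $2m$ of its vertices have margin greater than $E/(2m)$. Thus $J$ is $2m$-movable, contrary to the definition of $m(J)$.

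Hence $y$ and $x$ differ on fewer than $16m$ vertices of $J\setminus B$. For $v,v'\in B$, the number $|p_v-p_{v'}|$ is at most the number of differences between $v$ and $v'$ in the order. Therefore $\tau_y$ changes at most $64/\varepsilon+2$ times per piece, and (c) follows.
\end{proof}

\subsection{Proof of Theorem~\ref{t_alg}}

\begin{proof}[Proof of Theorem~\ref{t_alg}]
It suffices to compute, for each column $C_{i}$ and within the stated time, a list of $0/1$ vectors that contains the restriction of $x$ to $C_i$. Indeed, the size of a cut is a sum of terms that each depend on at most two consecutive columns. So the best choice of one vector from each list can be found by dynamic programming, in time polynomial in $n$ and the list sizes.

A \emph{rule} for a strand $B$ is a function $\tau\colon B\to\Theta$ that changes at most $c_0\log n$ times. \emph{Applying} it to $y$ means assigning $1$ to $v\in B$ if $g_v(y)<\tau(v)$, and $0$ otherwise. There are $2^{O(\log^2n)}$ rules, and they can be enumerated and applied without knowing $x$. An \emph{initial guess} on a column assigns $1$ to an initial part of the column in a fixed order. There are at most $n+1$ initial guesses. Put $E_r=2^{1-r}n^2$, so that one of them is $E_0$-accurate. Choose $L=O(\log n)$ with $E_L<1/(8n^2)$.

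\smallskip\noindent\emph{Mixed unit interval graphs.}
In round $0$, choose an initial guess on every $C_j$ with $|j-i|\le L$. In round $r=1,\dots,L$, treat every $C_j$ with $|j-i|\le L-r$ as follows: choose a rule for each of its four strands, and apply it to the guesses on $C_{j\pm1}$ from round $r-1$. We run through all possible choices and list the final guesses on $C_i$. One run uses $O(L^2)$ rules, so there are $2^{O(\log^4n)}$ runs.

A disjoint union of four $(E/8)$-cheap sets in a column is $(E/2)$-cheap. By Lemma~\ref{l_improve} and induction, in some run all guesses of round $r$ are $E_r$-accurate for every $r$. The final guess of this run agrees with $x$ on $C_i$.

\smallskip\noindent\emph{Unit interval graphs.}
Here all strands share the order $\prec$ of an ordered model, and one pass is enough. Choose initial guesses on $C_{i-L}$ and $C_{i+L}$, and one rule for each column strictly between them. Go through the vertices of these inner columns in the order $\prec$, and define $y_v$ by the rule of the column of $v$. This is possible because $g_v(y)$ involves only entries preceding $v$. List the resulting guess on $C_i$. One run uses $O(L)$ rules, so there are $2^{O(\log^3n)}$ runs.

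To see that some run succeeds, take $E_0$-accurate initial guesses. For an inner column $C_j$, put $r(j)=L-|j-i|$ and apply Lemma~\ref{l_improve} with $E=E_{r(j)-1}$. Perform the pass using the thresholds $\tau_y(v)$ from the lemma; by (a), they are determined when they are needed. Property (b) has no hypothesis on $y$. Hence the resulting vector $y$ is $E_{r(j)}$-accurate on every $C_j$ with $|j-i|\le L$. Since $r(j\pm1)\ge r(j)-1$, property (c) now shows that every $\tau_y$ used is a rule. So this pass is one of our runs. Its guess on $C_i$ is $E_L$-accurate and therefore agrees with $x$.
\end{proof}

\section{Hardness on unit interval graphs}\label{s_hard}

In this section we prove Theorem~\ref{t_hard}. We first show that MaxCut can simulate real variables with convex costs. Next, we express \textsc{Cover} by a quadratic form in which variables interact over distance $O(K)$. Edges join only consecutive columns, so these interactions must be passed on by other variables. The main step does this with $O(K)$ variables per column, at the price of weakening the interactions by a factor $K^{O(K)}$.

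\subsection{Linear and convex costs}

\begin{lemma}\label{l_linear}
Let $G$ be a graph on $p$ vertices given by an ordered model with columns $C_1,\dots,C_\ell$, where $\ell\le p$. Let $c\in\Z^{V(G)}$ have entries of absolute value at most $P$. In time polynomial in $p$ and $P$, one can construct a unit interval graph $G'$ and an integer $c'$ such that
\[
\min_{s\in\{\pm1\}^{V(G)}}\bigl(s^TMs+2c^Ts\bigr)=c'-4\mcs(G').
\]
\end{lemma}
\begin{proof}
We extend the ordered model by \emph{blocks}, that is, sets of vertices that lie in one column and are consecutive in $\prec$. Let $W=p(P+1)+1$. A \emph{layer} has one block of size $W$ in each of the columns $0,\dots,\ell+1$, and these blocks follow each other in $\prec$ by increasing column index. They are pairwise non-adjacent. A vertex outside the layer is adjacent to at most two of them, and to exactly two if it belongs to $G$.

For every $v\in V(G)$, insert one layer immediately before $v$ and one immediately after it. If $v\in C_j$, change the sizes of their blocks in column $j+1$ to $W+c_v$ and $W-c_v$, respectively. The vertex $v$ is adjacent only to the first of these two blocks. Every other vertex of $G$ is adjacent to both or to neither. So each $v\in V(G)$ has exactly $4pW+c_v$ neighbors in the layers. A layer vertex has at most $(4p-1)W+pP+p<4pW$ neighbors so far. Call all these vertices \emph{light}, and let $q$ be their number.

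Next, in each column $j=-1,\dots,\ell+3$, add a block $X_j$ of size $Z$ and a block $Y_j$ of size $Z+2pW$. Here $Z=C\ell q$ for a large absolute constant $C$. Put these \emph{heavy} blocks before all light vertices, and sort them by giving $X_j$ the key $2j$ and $Y_j$ the key $2j+3$. They form a path $X_{-1},Y_{-1},X_0,Y_0,\dots$ of blocks. The heavy neighbors of a light vertex in column $j$ are $X_j\cup Y_j\cup X_{j+1}\cup Y_{j+1}$. In particular, the two end blocks have no light neighbors. This defines $G'$; let $M'$ be its matrix.

For a sign vector $s$ on $G'$, the number $s^TM's$ equals $|V(G')|+2|E(G')|$ minus four times the size of the corresponding cut. Let $s$ minimize it. Denote by $z_0,\dots,z_r$ the sums of $s$ over the heavy blocks along the path, and by $Z_0,\dots,Z_r$ the sizes of these blocks. The terms involving light vertices contribute $O(qZ)$, so
\[
s^TM's=\sum_{i=0}^{r-1}(z_i+z_{i+1})^2-\sum_{i=1}^{r-1}z_i^2+O(qZ).
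\]
Comparison with a vector having $z_i=(-1)^iZ_i$ gives
\[
\sum_{i=0}^{r-1}(z_i+z_{i+1})^2+\sum_{i=1}^{r-1}(Z_i^2-z_i^2)=O(qZ)\le Z^2/100 .
\]
Thus $|z_i|\ge0.99Z$ and $|z_i+z_{i\pm1}|\le0.1Z$ for $0<i<r$. So for any vertex of the $i$-th block, the sum of $s$ over its neighbors has the sign of $-z_i$. By minimality, the vertex itself has the sign of $z_i$. Moreover, the signs alternate along the path.

After possibly negating $s$, all inner blocks $X_j$ are positive and all inner blocks $Y_j$ are negative. The heavy neighbors of every light vertex then sum to $-4pW$. Hence all neighbors of a layer vertex have a negative sum, and every layer vertex is positive. With these signs fixed, $s^TM's$ is the sum of a known constant, the function $s^TMs+2c^Ts$ of the signs on $G$, and the terms $z_0^2+2z_0z_1$ and $z_r^2+2z_rz_{r-1}$. The last two terms can be minimized separately, which determines $c'$.
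\end{proof}

\begin{lemma}\label{l_convex}
Let $\rho\le R$ be positive integers, and let $G$ be given by an ordered model with at most $R$ vertices and no empty column. For each vertex $v$, let $f_v\colon[-\rho,\rho]\to\R$ be a convex $R$-Lipschitz function whose values at rational points are rational and computable in polynomial time. Put
\[
F(z)=z^TMz+\sum_vf_v(z_v),\qquad z\in[-\rho,\rho]^{V(G)}.
\]
In time polynomial in $R$, one can construct a unit interval graph $G'$ and rationals $c'$ and $c''>0$ such that $|\min F-(c'-c''\mcs(G'))|\le1/R$.
\end{lemma}
\begin{proof}
Let $\Omega=10R^4$. Replace each $v$ by a block of $2\rho\Omega$ twins. Given signs on the twins, let $z_v$ be their sum divided by $2\Omega$. Then $z_v$ ranges over the multiples of $1/\Omega$ in $[-\rho,\rho]$, and the quadratic form of the new graph equals $4\Omega^2z^TMz$. Give the $i$-th twin of $v$ the coefficient
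\[
c_{v,i}=\Bigl\lfloor\Omega^2\Bigl(f_v\bigl(-\rho+\tfrac i\Omega\bigr)-f_v\bigl(-\rho+\tfrac{i-1}\Omega\bigr)\Bigr)\Bigr\rfloor .
\]
By convexity, these integers are nondecreasing in $i$. For a given $z_v$, it is therefore best to make an initial part of the twins positive. Their contribution to $2c^Ts$ is then $4\Omega^2f_v(z_v)$ plus a known constant, with an error of at most $8\rho\Omega$. After division by $4\Omega^2$, the total error is at most $2R^2/\Omega$. Restricting $z$ to multiples of $1/\Omega$ changes $\min F$ by at most $3R^3/\Omega$. It remains to apply Lemma~\ref{l_linear}.
\end{proof}

\subsection{A banded quadratic form}

Fix an instance of \textsc{Cover}. By adding lists of empty sets, we may assume that $K$ exceeds any required constant and that $N\le K^K$. The new value of $K^K$ is polynomial in the original $K^KN$. Our goal is now a construction in time $K^{O(K)}$. Put $d=64(K+1)$.

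\begin{lemma}\label{l_form}
In polynomial time, one can construct a set $T$ of at most $5KN$ even integers in $[0,64KN]$, non-empty sets $\Gamma_t\subseteq\{0,\dots,KN\}$ and numbers $d_t\in\{1,2,3\}$ for $t\in T$, and numbers $\kappa_r\in\{0,\pm1\}$ for $r\ge1$, with $\kappa_r=0$ for $r>d$, such that the following holds. The minimum of
\[
\Phi(\gamma)=\sum_{t\in T}d_t\gamma_t^2+\sum_{t,t'\in T,\ t\ne t'}\kappa_{|t-t'|}\gamma_t\gamma_{t'}
\]
over $\gamma\in\Gamma=\prod_{t\in T}\Gamma_t$ is $0$ if the instance has a solution, and at least $1$ otherwise.
\end{lemma}
\begin{proof}
Number the lists, and the sets in each list, from $0$. For each element $a$ and each list $b$, create a \emph{cell} $i=aK+b$ with three variables. The first two are $p_i\in\{0,\dots,K-1\}$ and $q_i\in\{0,K,\dots,(N-1)K\}$. The third one, $s_i$, ranges over the sums $p+q$ of such numbers for which $p\ne b$ or the set number $q/K$ of list $b$ contains $a$. If $b<K-1$, add a variable $p'_i$ with the range of $p_i$. If $a<N-1$, add a variable $q'_i$ with the range of $q_i$. Let
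\[
\Phi=\sum(s_i-p_i-q_i)^2+\sum\bigl[(p'_i-p_i)^2+(p'_i-p_{i+1})^2\bigr]+\sum\bigl[(q'_i-q_i)^2+(q'_i-q_{i+K})^2\bigr],
\]
where the sums run over the existing variables $s_i$, $p_i'$, and $q_i'$, respectively.

If $\Phi=0$, then $q_i$ depends only on $b$ and selects a set from list $b$. Also, $p_i$ depends only on $a$. Since $p+q$ determines $p$ and $q$, the set selected from list $p_i$ contains $a$. Conversely, every solution gives a zero of $\Phi$. All other values of $\Phi$ are positive integers.

Place $p_i,p'_i,q_i,q'_i,s_i$ at the positions $64i+2$, $64i+4$, $64i+8$, $64i+16$, $64i+32$, and let $T$ be the set of occupied positions. The coefficient of a product of two distinct variables depends only on their kinds and on the difference of their cell indices. It is zero if the kinds are equal. The twenty differences of distinct numbers from $\{2,4,8,16,32\}$ are distinct and nonzero modulo $64$. Hence the coefficient depends only on the distance between the positions, and $\Phi$ has the required form.
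\end{proof}

\subsection{Passing interactions along the columns}

Let $\kappa$ be the polynomial of degree at most $d$ with
\[
\kappa(2-2\cos\omega)=2\sum_{r=1}^d\kappa_r\cos r\omega .
\]
By the recurrence for Chebyshev polynomials, its coefficients have absolute value $2^{O(d)}$. Put $k=2d$ and $\eta=k^{-5k}$. Let $U$ be the $k\times k$ matrix with $U_{il}=1$ for $l\le i$ and $U_{il}=0$ otherwise. For positive diagonal matrices $D_a$ and $D_b$ with entries $D_{a,i}$ and $D_{b,i}$, define
\[
G_a(\lambda)=\one^T(D_a-\lambda UD_b^{-1}U^T)^{-1}\one,\qquad
G_b(\lambda)=\one^T(D_b-\lambda U^TD_a^{-1}U)^{-1}\one .
\]
The interaction that our graph passes on will be described by $4G_a+(4-\lambda)G_b$. We arrange that the residues of the two summands almost cancel, and that what remains is a prescribed function.

\begin{lemma}\label{l_jacobi}
In time polynomial in $k$, one can compute rational matrices $D_a,D_b$ with diagonal entries in $[1,10^6k^4]$ and a rational $\beta\in(0,4]$ such that $\|D_a^{-1/2}UD_b^{-1/2}\|\le10^{-3}$ and, for all $\lambda\in[0,4]$,
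\[
G_a(\lambda)\le0.95,\qquad G_b(\lambda)\le10^{-5},\qquad
\bigl|4G_a(\lambda)+(4-\lambda)G_b(\lambda)-\beta+\eta\kappa(\lambda)\bigr|\le\eta k^{-k/4}.
\]
\end{lemma}
\begin{proof}
Let $\lambda_m=10^6m^4$ for $m=1,\dots,k$, and let $\Delta(\lambda)=\prod_m(1-\lambda/\lambda_m)$.

\smallskip\noindent\emph{Step 1: prescribing the residues.}
We claim that for any positive $P_1,\dots,P_k$ there are $D_a,D_b$ with
\begin{equation}\label{e_residues}
G_a(\lambda)=\sum_m\frac{P_m}{\lambda_m-\lambda},\qquad
G_b(\lambda)=\sum_m\frac{Q_m}{\lambda_m-\lambda},\qquad
Q_m=\frac1{\lambda_mP_m\Delta'(\lambda_m)^2}.
\end{equation}
We use the following classical fact, see~\cite{dBG}. Given distinct real numbers $\lambda_m$ and positive weights with sum one, there is a symmetric tridiagonal matrix $J$ with negative off-diagonal entries and eigenvalues $\lambda_m$ whose unit eigenvectors $\xi_m$ have the given weights as their squared first coordinates. The numbers $J_{ii}$ and $J_{i+1,i}^2$ are the recurrence coefficients of the monic orthogonal polynomials for these points and weights.

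Apply this with $\xi_m(1)^2=P_m/\sum_lP_l$. In the Cholesky factorization $J=LL^T$, the matrix $L$ is lower bidiagonal, with positive diagonal and negative subdiagonal. Put $D_{b,1}=\sum_lP_l$, and determine the other entries successively from
\[
L_{ii}^2=D_{b,i}D_{a,i},\qquad L_{i+1,i}^2=D_{b,i+1}D_{a,i}.
\]
Then $L=D_b^{1/2}U^{-1}D_a^{1/2}$, so $\|D_a^{-1/2}UD_b^{-1/2}\|=\|L^{-1}\|=10^{-3}$. The vectors $U^{-1}\one$ and $(U^T)^{-1}\one$ are the first and the last standard basis vector. Hence
\[
G_a(\lambda)=D_{b,1}\bigl[(LL^T-\lambda I)^{-1}\bigr]_{11},\qquad
G_b(\lambda)=D_{a,k}\bigl[(L^TL-\lambda I)^{-1}\bigr]_{kk}.
\]
This gives the formula for $G_a$. The unit eigenvectors of $L^TL$ are $L^T\xi_m/\sqrt{\lambda_m}$, so the formula for $G_b$ holds with $Q_m=D_{a,k}L_{kk}^2\xi_m(k)^2/\lambda_m$. By Cramer's rule,
\[
\bigl[(J-\lambda I)^{-1}\bigr]_{k1}=\pm\frac{\prod_{i<k}L_{ii}L_{i+1,i}}{\Delta(\lambda)\det J}.
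\]
Its residue at $\lambda_m$ is $-\xi_m(1)\xi_m(k)$. Therefore
\[
\lambda_mP_mQ_m=\frac{\bigl(\prod_{i\le k}L_{ii}^2\bigr)\bigl(D_{b,1}D_{a,k}\prod_{i<k}L_{i+1,i}^2\bigr)}{\Delta'(\lambda_m)^2(\det J)^2}.
\]
Each factor in the numerator equals $\prod_iD_{a,i}D_{b,i}=\det J$. This proves \eqref{e_residues}. For rational $P_m$, the matrices $D_a,D_b$ are rational and are obtained in polynomial time by Gram--Schmidt orthogonalization.

\smallskip\noindent\emph{Step 2: the size bounds.}
Put $\sigma_m=1/(\lambda_m|\Delta'(\lambda_m)|)=\prod_{l\ne m}|1-m^4/l^4|^{-1}$. We have
\[
\prod_{l\ne m}\Bigl|1-\frac{m^2}{l^2}\Bigr|=\frac{(k-m)!\,(k+m)!}{2\,(k!)^2}\ge\frac12,
\]
so $\sigma_m\le2\prod_{l\ne m}(1+m^2/l^2)^{-1}$. This yields $\sigma_1\le1.36$, $\sigma_2\le0.28$, and $\sigma_m\le0.2\cdot2^{2-m}$ for $m\ge3$. Thus $\sum_m\sigma_m\le1.84$.

We shall take $P_m=\theta_m\lambda_m\sigma_m$ with $\theta_m\in[0.49,0.51]$, so that $Q_m=\sigma_m/\theta_m$. The bounds on $G_a$ and $G_b$ then follow from \eqref{e_residues}, and $\beta=\sum_mQ_m$ is at most $4$. Since $G_a(0)=\sum_i1/D_{a,i}$ and $G_b(0)=\sum_i1/D_{b,i}$, all diagonal entries are at least $1$. They are at most $\lambda_k$, because $D_{a,i}D_{b,i}=L_{ii}^2\le J_{ii}\le\lambda_k$.

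\smallskip\noindent\emph{Step 3: the choice of $\theta_m$.}
By \eqref{e_residues},
\begin{equation}\label{e_cancel}
4G_a(\lambda)+(4-\lambda)G_b(\lambda)-\beta
=\sum_m\frac{4\theta_m-(1-4/\lambda_m)/\theta_m}{|\Delta'(\lambda_m)|\,(\lambda_m-\lambda)}.
\end{equation}
Let $\Pi$ consist of the terms of $\kappa\Delta$ of degree less than $k$. The coefficient of $\lambda^i$ in $\Delta$ is at most $1/i!$ in absolute value, and only coefficients with $i\ge k/2$ contribute to $\kappa\Delta-\Pi$. Also, $\Delta\ge\frac12$ on $[0,4]$. For large $k$ we get
\[
|\kappa-\Pi/\Delta|\le\frac{2^{O(k)}}{(k/2)!}\le k^{-k/3}\quad\text{on }[0,4],
\qquad\text{and}\qquad
\eta|\Pi(\lambda_m)|\le\eta\,2^{O(k)}k^{4k}\le0.01 .
\]
The numerator in \eqref{e_cancel} is below $-0.07$ at $\theta_m=0.49$ and above $0.07$ at $\theta_m=0.51$. So we can make it equal to $\eta\,\Pi(\lambda_m)\sgn\Delta'(\lambda_m)$. The right side of \eqref{e_cancel} is then the partial fraction expansion of $-\eta\Pi/\Delta$. Finally, we replace each $\theta_m$ by a rational approximation with $O(k\log k)$ bits, which changes that side by at most $\eta k^{-k/3}$ on $[0,4]$.
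\end{proof}

Shift $T$ by $k^2$, and choose $\ell=O(KN+k^2)$ with $T\subseteq[k^2,\ell-k^2]$. Consider sequences $w=(a_t,b_t)_{t\in\Z}$ with $a_t,b_t\in\R^k$ that vanish for $t\notin[0,\ell]$. Define
\begin{gather*}
\F(w)=\sum_t\bigl(a_t^TD_aa_t+b_t^TD_bb_t+2a_t^TU(b_t-b_{t-1})\bigr),\\
\phi_t=\one^T(b_{t-1}+a_t),\qquad\psi_t=\one^T(a_t+b_t).
\end{gather*}
For $t\in T$, put $\beta_t=\beta+\eta d_t$. For $\gamma\in\Gamma$, put
\[
\Psi(\gamma)=\min_w\Bigl(\F(w)+2\sum_{t\in T}\gamma_t(\phi_t+\psi_t)\Bigr)+\sum_{t\in T}\beta_t\gamma_t^2 .
\]

\begin{lemma}\label{l_transmit}
For every $w$, we have $\F(w)\ge\frac12\|w\|^2$ and $\|\phi\|,\|\psi\|\le0.98\sqrt{\F(w)}$. For every $\gamma\in\Gamma$, we have $|\Psi(\gamma)-\eta\Phi(\gamma)|\le\eta/10$.
\end{lemma}
\begin{proof}
First allow all square-summable sequences $w$. In the variables $D_a^{1/2}a_t$ and $D_b^{1/2}b_t$, the form $\F$ has matrix $I+X$ with $\|X\|\le2\cdot10^{-3}$. This gives the first inequality.

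Use the transforms $\hat a(\omega)=\sum_ta_te^{-it\omega}$ and $\hat b(\omega)=\sum_tb_te^{-i(t+1/2)\omega}$. Put $s=2\sin(\omega/2)$ and $\lambda=s^2=2-2\cos\omega$. By Parseval's identity, $\F$ is the average over $\omega\in[-\pi,\pi]$ of the Hermitian form in $(\hat a,\hat b)$ with matrix
\[
\begin{pmatrix}D_a&isU\\-isU^T&D_b\end{pmatrix}.
\]
The diagonal blocks of its inverse are the matrices in the definitions of $G_a(\lambda)$ and $G_b(\lambda)$. The off-diagonal blocks of the inverse are purely imaginary. By the Cauchy--Schwarz inequality, $\sum_t(\one^Ta_t)^2\le0.95\,\F(w)$ and $\sum_t(\one^Tb_t)^2\le10^{-5}\F(w)$. Since $\sqrt{0.95}+\sqrt{10^{-5}}<0.98$, the bounds on $\phi$ and $\psi$ follow.

The transform of $\phi+\psi$ is $2\cdot\one^T\hat a+2\cos(\omega/2)\one^T\hat b$. Its coefficients are real, so the off-diagonal blocks do not contribute when we complete the square. Thus the minimum in the definition of $\Psi$, taken over all square-summable $w$, equals
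\[
-\frac1{2\pi}\int_{-\pi}^{\pi}\bigl(4G_a(\lambda)+(4-\lambda)G_b(\lambda)\bigr)\Bigl|\sum_{t\in T}\gamma_te^{-it\omega}\Bigr|^2d\omega .
\]
By Lemma~\ref{l_jacobi}, this is $-\beta\|\gamma\|^2+\eta\sum_{t\ne t'}\kappa_{|t-t'|}\gamma_t\gamma_{t'}$, with an error of at most $\eta k^{-k/4}\|\gamma\|^2$.

In the rescaled variables, the same minimum is $-\sum_{r\ge0}g^T(-X)^rg$. Here $g$ is the coefficient vector of the linear term; it has norm $O(\|\gamma\|)$ and is supported on indices in $T\cup(T-1)$. Restricting $w$ to $[0,\ell]$ replaces $X$ by a principal submatrix. Since $X$ links only indices at distance at most one, the terms with $r<k^2-1$ do not change. So the minimum changes by $O(2^{-k^2}\|\gamma\|^2)$. Finally, $\|\gamma\|^2\le5(KN)^3\le5K^{3K+3}$ and $k>128K$, so the total error is at most $\eta/10$ for large $K$.
\end{proof}

\subsection{Proof of Theorem~\ref{t_hard}}

\begin{proof}[Proof of Theorem~\ref{t_hard}]
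We construct an input for Lemma~\ref{l_convex} with $\rho=5KN$. We use the same symbol for a vertex and its real variable. The notation $O^*(\cdot)$ hides a factor $\rho^{O(1)}$ with an absolute exponent. Let $\delta=\eta\rho^{-C}$, where $C$ is a sufficiently large constant.

\smallskip\noindent\emph{The graph.}
For $0\le t\le\ell$, put vertices $a_{t,1},\dots,a_{t,k}$ in column $2t$ and $b_{t,1},\dots,b_{t,k}$ in column $2t+1$. For $0\le t\le\ell+1$, put a vertex $r_t$ in column $2t$. For $t\in T$, put $u_t$ in column $2t$, both $v_t$ and $v'_t$ in column $2t+1$, and $u'_t$ in column $2t+2$.

The order starts with $r_0\prec r_1\prec\dots\prec r_{\ell+1}$, where for each $t\in T$ we insert
\[
r_t\prec v_t\prec u_t\prec u'_t\prec v'_t\prec r_{t+1}.
\]
It continues with all vertices $b_{t,1}$, all $a_{t,1}$, all $b_{t,2}$, all $a_{t,2}$, and so on.

By \eqref{e_order}, $a_{t,i}\sim b_{t,l}$ if and only if $l\le i$, and $a_{t,i}\sim b_{t-1,l}$ if and only if $l>i$. Each remaining vertex is adjacent to exactly those $a$- and $b$-vertices that lie in its own or the previous column. Among the remaining vertices, the only edges between different columns are $u_tv_t$ and $u'_tv'_t$. Reading absent variables as zero, we obtain
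\begin{align*}
z^TMz={}&2\sum_ta_t^TU(b_t-b_{t-1})+\sum_{t=0}^{\ell+1}(r_t+u_t+u'_{t-1}+\phi_t)^2\\
&+\sum_{t\in T}\bigl[(v_t+v'_t)^2+2(v_t+v'_t)\psi_t+2u_tv_t+2u'_tv'_t\bigr].
\end{align*}

\smallskip\noindent\emph{The costs.}
For $t\in T$, let $\pi_t(y)=(y-\gamma^-)(\gamma^+-y)$ if $y$ lies between consecutive elements $\gamma^-<\gamma^+$ of $\Gamma_t$, and let $\pi_t(y)=\dist(y,\Gamma_t)$ otherwise. Then $y^2+\pi_t(y)$ is convex and $\pi_t(y)\ge\frac12\dist(y,\Gamma_t)$.

The costs of $a_{t,i}$ and $b_{t,i}$ are $D_{a,i}a_{t,i}^2$ and $D_{b,i}b_{t,i}^2$. For $t\notin T$, the cost of $r_t$ is zero. For $t\in T$, write $y_t=-v_t$ and $y'_t=v'_t/(1+\delta)$, and use the costs
\begin{gather*}
f_{r_t}=\frac{\delta}{1-\delta}\,r_t^2,\qquad f_{u_t}=(1-\delta)u_t^2,\qquad f_{u'_t}=(u'_t)^2,\\
f_{v_t}=(1+\delta+\delta^2\beta_t)y_t^2+\pi_t(y_t),\qquad f_{v'_t}=(1+\delta)(y'_t)^2+\pi_t(y'_t).
\end{gather*}
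All costs are convex. Let $F$ be the resulting function from Lemma~\ref{l_convex}.

\smallskip\noindent\emph{Eliminating $r$, $u$, and $u'$.}
We minimize over all real values of these variables. Recall that $T$ contains no two consecutive integers. For $t\notin T$, the square containing $r_t$ can be made zero. For $t\in T$, this square and $f_{r_t}$ together have minimum $\delta(u_t+\phi_t)^2$. The terms containing $u_t$ then have minimum $-(v_t+\delta\phi_t)^2+\delta\phi_t^2$, attained at $u_t=-v_t-\delta\phi_t$. The terms containing $u'_t$ have minimum $-(v'_t)^2$, attained at $u'_t=-v'_t$. With $e_t=y'_t-y_t$, what remains is
\begin{align*}
\tilde F=\F(w)+\sum_{t\in T}\bigl[&(1+\delta)(e_t^2+2e_t\psi_t)+2\delta y_t(\phi_t+\psi_t)+\delta^2\beta_ty_t^2\\
&+(\delta-\delta^2)\phi_t^2+\pi_t(y_t)+\pi_t(y'_t)\bigr].
\end{align*}
We claim that the minimum of $F$ over the box $[-\rho,\rho]^{V(G)}$ satisfies
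\begin{equation}\label{e_final}
\bigl|\min F-\delta^2\min_{\gamma\in\Gamma}\Psi(\gamma)\bigr|=O^*(\delta^3).
\end{equation}

For the upper bound, take $\gamma\in\Gamma$, and let $w^*$ attain the minimum in $\Psi(\gamma)$. That minimum is at most zero, so $\F(w^*)=O(\|\gamma\|^2)$ by Lemma~\ref{l_transmit}. Put $y=y'=\gamma$ and $w=\delta w^*$, and choose $r,u,u'$ optimally. All variables have absolute value at most $KN+1$, so this point lies in the box. There $F=\delta^2\Psi(\gamma)+O^*(\delta^3)$.

For the lower bound, consider a minimizer of $F$ in the box. By the upper bound, $\tilde F\le F\le O^*(\delta^2)$ at this point. Lemma~\ref{l_transmit} gives $2\sum_t|e_t\psi_t|\le0.98(\|e\|^2+\F(w))$. Together with $|y_t|\le\rho$, this yields
\[
\tilde F\ge0.01\bigl(\F(w)+\|e\|^2\bigr)-O^*(\delta)\sqrt{\F(w)}+\sum_{t\in T}\bigl(\pi_t(y_t)+\pi_t(y'_t)\bigr).
\]
Hence $\F(w)$, $\|e\|^2$, and the last sum are all $O^*(\delta^2)$. So both $y_t$ and $y'_t$ are within $O^*(\delta^2)$ of an element of $\Gamma_t$. As $|e_t|=O^*(\delta)$, it is the same element $\gamma_t$ for both, and in fact $|e_t|=O^*(\delta^2)$. Since $\|\phi\|,\|\psi\|=O^*(\delta)$, we conclude that
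\[
F\ge\tilde F\ge\F(w)+2\delta\sum_{t\in T}\gamma_t(\phi_t+\psi_t)+\delta^2\sum_{t\in T}\beta_t\gamma_t^2-O^*(\delta^3)
\ge\delta^2\Psi(\gamma)-O^*(\delta^3).
\]
This proves \eqref{e_final}.

\smallskip\noindent\emph{Passing to MaxCut.}
For large $C$, the error in \eqref{e_final} is at most $\delta^2\eta/10$. By Lemmas~\ref{l_form} and~\ref{l_transmit}, $\min F\le0.2\,\delta^2\eta$ if the instance has a solution, and $\min F\ge0.8\,\delta^2\eta$ otherwise. The number of vertices, the Lipschitz constants, $\rho$, and $10/(\delta^2\eta)$ are all bounded by some $R=K^{O(K)}$. Apply Lemma~\ref{l_convex} with this $R$. The instance has a solution if and only if $c'-c''\mcs(G')\le\delta^2\eta/2$, that is, if and only if $\mcs(G')\ge\lceil(c'-\delta^2\eta/2)/c''\rceil$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c_main}]
Part (i) follows from Theorem~\ref{t_alg}. The existence of a dominating set of size at most $K$ is the special case of \textsc{Cover} in which every list consists of all closed neighborhoods. This problem is $\mathsf W[2]$-complete~\cite{DF}, so Theorem~\ref{t_hard} gives the first claim of (ii).

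Given a CNF formula, split its variables into $K=\Theta(\sqrt{v/\log v})$ groups of size $O(\sqrt{v\log v})$. For each group and each assignment of its variables, list the set of clauses satisfied by that assignment. After padding by repeated sets and by elements contained in every set, this is an equivalent instance of \textsc{Cover} with $K^KN\le2^{O(\sqrt{v\log v})}s$. Theorem~\ref{t_hard} now gives the rest of (ii). It also gives (iii), since for 3-SAT we may assume $s=v^{O(1)}$.
\end{proof}

\section{Conclusion}

MaxCut on unit and on mixed unit interval graphs can be solved in quasi-polynomial time, but not in polynomial time unless $\mathsf{FPT}=\mathsf W[2]$. In particular, under this assumption the algorithms of~\cite{BKN,BES17} cannot be repaired within polynomial time.

We have not determined the best exponent $c$ in a running time $2^{O(\log^cn)}$. Theorem~\ref{t_alg} gives $c\le3$ for unit interval graphs and $c\le4$ for mixed ones, while Corollary~\ref{c_main} is evidence against $c<2$. Each rule in our algorithm spends $O(\log n)$ bits on each of its $O(\log n)$ changes. A total of $O(\log n)$ bits per rule would give time $n^{O(\log n)}$ on unit interval graphs, and we leave open whether this is possible. It is also open whether the mixed class is really harder, or whether the single pass can be extended to edges within a row.

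\end{document}
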